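\documentclass[10pt,reqno,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Extreme $abc$ triples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D75, 11H31, 11G05}
\begin{abstract}
\noindent
We prove that there are infinitely many coprime solutions of $a+b=c$ with
$c>\rad(abc)\exp(6.83\sqrt{\log c}/\log\log c)$, and we obtain a corresponding
lower bound in Szpiro's conjecture. The proof uses a resonator with matrix
coefficients to find short lattice vectors in the $\ell_1$ norm. All results are
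unconditional.
\end{abstract}
\maketitle

\section{Introduction}

An $abc$ triple consists of coprime positive integers with $a+b=c$, and its radical
$\rad(abc)$ is the product of the primes which divide $abc$. The conjecture of Masser
and Oesterl\'e states that $c\ll_\epsilon \rad(abc)^{1+\epsilon}$. Our subject is
the opposite problem of constructing triples for which $c$ exceeds the radical by as
much as possible. Stewart and Tijdeman \cite{ST} proved that
\begin{equation}
   c>\rad(abc)\exp\left(C\,\frac{\sqrt{\log c}}{\log\log c}\right)
   \label{eq:abc}
\end{equation}
holds for infinitely many triples whenever $C<4$. Van Frankenhuysen \cite{vF} brought
in the theory of sphere packings and reached $C=6.068$. The best published value is
$C=6.563$, due to Bright \cite{Br}. He showed that if every lattice of determinant one
and of large dimension $n$ has a non-zero vector of $\ell_1$ norm at most $\kappa n$,
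then any
\begin{equation}
   C<4\sqrt{2/(e\kappa)}
   \label{eq:bright}
\end{equation}
is admissible.

To bound $\kappa$ is to bound the density of a lattice packing of cross-polytopes,
that is, of $\ell_1$ balls. Bright used a theorem of Rankin \cite{Ra} from 1948, proved
by Blichfeldt's method, which gives the density bound $(0.7428\ldots+o(1))^n$ and hence
$\kappa\approx0.2733$. Sah, Sawhney, Stoner, and Zhao \cite{SSSZ} obtained exponential
improvements on the classical bounds for $\ell_p$ balls with $p>1.494\ldots$, and they
record that Rankin's bound remained the best known for translates of the
cross-polytope. The recent progress on spheres does not alter this. For instance, the
density bound $(\sqrt{e/2\pi}+o(1))^n$ of \cite{Op}, applied to the inscribed
balls, only gives $(e/\pi+o(1))^n$ for cross-polytopes, and $e/\pi=0.865\ldots$.

We shall improve Rankin's bound by an exponential factor and thereby produce more
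extreme triples. Our main result is the following.

\begin{theorem} \label{thm:abc}
There are infinitely many $abc$ triples with
\[
   c>\rad(abc)\exp\left(6.83\,\frac{\sqrt{\log c}}{\log\log c}\right).
\]
\end{theorem}

We stress that this improves the constant in (\ref{eq:abc}) and not the order of
magnitude of the exponent. Robert, Stewart, and Tenenbaum \cite{RST} conjecture that
the true order is $\sqrt{\log c/\log\log c}$, and that problem remains open. By the
Minkowski--Hlawka theorem $\kappa$ cannot be smaller than $1/(2e)$, so
(\ref{eq:bright}) can never yield a constant larger than $8$.

There is a parallel question for an elliptic curve over $\mathbb{Q}$ with minimal
discriminant $\Delta$ and conductor $N$. Szpiro's conjecture states that
$|\Delta|\ll_\epsilon N^{6+\epsilon}$. Masser \cite{Ma} proved the next theorem with
any constant less than $24$ in place of $40.98$.

\begin{theorem} \label{thm:szpiro}
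There are infinitely many semistable elliptic curves over $\mathbb{Q}$ with
\[
   |\Delta|>N^6\exp\left(40.98\,\frac{\sqrt{\log N}}{\log\log N}\right).
\]
\end{theorem}

Both results depend on a theorem in the geometry of numbers. We state it for periodic
sets, since they require almost no more work than lattices.

\begin{theorem} \label{thm:short}
Let $\kappa_0=0.2523$ and let $n$ be sufficiently large. Every periodic subset of
$\R^n$ with $\rho$ points per unit volume contains distinct points $x,x'$ such that
\[
   \sum_{i=1}^n|x_i-x_i'|\le \kappa_0\, n\,\rho^{-1/n}.
\]
Consequently, every packing of $\R^n$ by translates of a cross-polytope has density
at most $0.686^n$.
\end{theorem}

\section{Notation}

We write $|x|_1=\sum_i|x_i|$ for $x\in\R^n$, and
\[
   \LL(t)=\frac{\sqrt{\log t}}{\log\log t}\qquad (t\ge 3).
\]
The function $\LL$ is increasing for $\log t\ge e^2$. As usual, $\pi(y)$ is the number
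of primes up to $y$ and $\vartheta(y)=\sum_{p\le y}\log p$.

A periodic set is a union $X=\bigcup_{j=1}^m(x^{(j)}+\Lambda)$ of $m$ distinct cosets
of a lattice $\Lambda\subset\R^n$ of full rank. It has $\rho=m/\det\Lambda$ points per
unit volume. We put
\[
   \Lambda^*=\{\eta\in\R^n:\eta\cdot\lambda\in2\pi\Z\text{ for all }\lambda\in\Lambda\},
   \qquad \T=\R^n/\Lambda^*.
\]
Integrals over $\T$ are taken with respect to Lebesgue measure. The volume $V$ of $\T$
satisfies
\begin{equation}
   mV=(2\pi)^n\rho .
   \label{eq:mV}
\end{equation}

For a complex matrix $A$ we let $\|A\|=(\tr A^*A)^{1/2}$ be its Hilbert--Schmidt norm
and $\|A\|_{\mathrm{op}}$ its operator norm. We call $A$ positive if it is Hermitian and
positive semidefinite, and $A\le B$ means that $B-A$ is positive. The entropy of a
positive matrix with eigenvalues $\mu_k$ is
\[
   H(A)=-\sum_k\mu_k\log\mu_k ,
\]
where $0\log0=0$. We do not require here that $\tr A=1$.

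\section{Explanation of the method}

Let $X$ be a periodic set and let $w(x)\ge0$ be weights on the difference set $X-X$.
We consider the two sums
\[
   S_1=\sum_{x\in X-X}w(x)\,|x|_1
   \quad\text{and}\quad
   S_2=\sum_{\substack{x\in X-X\\ x\ne0}}w(x).
\]
If $S_2>0$, then
\begin{equation}
   \min_{\substack{x\in X-X\\ x\neq0}}|x|_1\le \frac{S_1}{S_2}.
   \label{eq:ratio}
\end{equation}
As in Soundararajan's resonance method \cite{So}, we take the weight to be the square of
an auxiliary function, the resonator. It has to favour short vectors, and we must be
able to estimate both sums while knowing only the density of $X$.

For a lattice, one may start from a product $f(\xi_1)\cdots f(\xi_n)$, sum its square
over translates by $\Lambda^*$, take the square root, and use the Fourier coefficients
of the result. Then $S_1$ is controlled by the smoothness of $f$, and $S_2$ is close to
one when the entropy of $f^2$ is small in terms of $\rho$. This is an $\ell_1$ relative
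of Levenshtein's sphere packing bound \cite{Le} and of the covering arguments for codes
in \cite{NS} and \cite{Sa}. We gain more by letting $f$ take values in positive matrices
which do not commute. The possibility of such a gain was discovered for binary and
spherical codes in \cite[Chapter 2]{Op}. It was expressed in terms of
classical--quantum channels by Alrabiah and Guruswami \cite{AG}, and Salmon \cite{Sal}
developed it for spheres using Gaussian states. Proposition \ref{prop:main} below is an
analogue for $(\R^n,|\cdot|_1)$ of the ``pretty good criterion'' of \cite{AG}. We prove
it directly, and in Section \ref{sec:short} we apply it to a rational matrix function
suited to the $\ell_1$ norm.

Let $F$ be a continuous function from $\R$ to the positive $d\times d$ matrices such that
\[
   \int_\R\|F(\xi)\|^2\,d\xi=1,\qquad \|F(\xi)\|\ll(1+|\xi|)^{-2},
\]
and such that the energy
\[
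   \E=\frac1{2\pi}\int_\R\int_\R\frac{\|F(\xi)-F(\xi')\|^2}{(\xi-\xi')^2}\,d\xi\,d\xi'
\]
is finite. We call such a function admissible, and we associate to it
\[
   \Omega=\int_\R F(\xi)^2\,d\xi,\qquad
   h_1=\int_\R H(F(\xi)^2)\,d\xi,\qquad
   h_2=H(\Omega).
\]

We now define the weights. For $\xi\in\R^n$ let
\[
   F_n(\xi)=F(\xi_1)\otimes\cdots\otimes F(\xi_n),
\]
and let $\Pi(\xi)$ be the $m\times m$ matrix with entries
$m^{-1}e^{i\xi\cdot(x^{(j)}-x^{(k)})}$. This is an orthogonal projection of rank one. Put
\begin{equation}
   G(\xi)=\Bigg(\sum_{\eta\in\Lambda^*}\Pi(\xi+\eta)\otimes F_n(\xi+\eta)^2\Bigg)^{1/2}.
   \label{eq:G}
\end{equation}
Taking traces and unfolding, we see that the series converges almost everywhere and
that $\int_\T\|G\|^2=1$. We regard $G$ as an $m\times m$ array of blocks $G_{jk}$ of size
$d^n\times d^n$. The resonator is the family of Fourier coefficients
\begin{equation}
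   R_{jk}(\lambda)=V^{-1/2}\int_\T G_{jk}(\xi)e^{-i\lambda\cdot\xi}\,d\xi
   \qquad(\lambda\in\Lambda),
   \label{eq:R}
\end{equation}
and our weights are
\[
   w(x)=\sum_{\substack{j,k,\lambda\\ \lambda+x^{(k)}-x^{(j)}=x}}\|R_{jk}(\lambda)\|^2 .
\]
By Parseval's identity $\sum_xw(x)=1$.

\begin{proposition} \label{prop:main}
Let $F$ be admissible and let $w$ be as above. \\
$(i)$ For every periodic set $X\subset\R^n$ we have $S_1\le n\E$. \\
$(ii)$ Let $\epsilon>0$. If $(2\pi)^n\rho\ge e^{n(h_1-h_2+3\epsilon)}$, then
$S_2=1-o(1)$ as $n\to\infty$. The rate of convergence depends only on $F$ and
$\epsilon$.
\end{proposition}

\begin{proof}
We require two standard facts about positive matrices. The first is L\"owner's theorem
that $A\le B$ implies $A^{1/2}\le B^{1/2}$. The second is the case of Lieb's theorem
\cite{Li} which states that $(A,B)\mapsto\tr(A^{1/2}B^{1/2})$ is jointly concave. This
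function is also continuous and homogeneous of degree one. Hence, for convergent series
of positive matrices,
\begin{equation}
   \tr\Bigg(\Big(\sum_\eta A_\eta\Big)^{1/2}\Big(\sum_\eta B_\eta\Big)^{1/2}\Bigg)
   \ge\sum_\eta\tr\big(A_\eta^{1/2}B_\eta^{1/2}\big).
   \label{eq:lieb}
\end{equation}

$(i)$ For $t\in\R^n$ let $D_t$ be the unitary matrix
$\diag(e^{it\cdot x^{(j)}})_{j\le m}\otimes I$. By (\ref{eq:G}),
\[
   \big(D_t^*G(\xi+t)D_t\big)^2
   =\sum_{\eta\in\Lambda^*}\Pi(\xi+\eta)\otimes F_n(\xi+\eta+t)^2 .
\]
Since $\Pi$ is a projection of trace one, (\ref{eq:lieb}) gives
\[
   \tr\big(G(\xi)D_t^*G(\xi+t)D_t\big)
   \ge\sum_{\eta\in\Lambda^*}\tr\big(F_n(\xi+\eta)F_n(\xi+\eta+t)\big).
\]
The left side equals
\[
   \sum_{j,k}e^{it\cdot(x^{(k)}-x^{(j)})}\tr\big(G_{jk}(\xi)^*G_{jk}(\xi+t)\big).
\]
We integrate over $\T$, using Parseval's identity on the left and unfolding on the
right. The result is
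\[
   \sum_xw(x)e^{it\cdot x}\ge\prod_{i=1}^n\phi(t_i),
   \quad\text{where}\quad
   \phi(s)=\int_\R\tr\big(F(\xi)F(\xi+s)\big)\,d\xi ,
\]
and both sides are real. Note that $\phi(0)=1$. Letting $t$ have a single non-zero
coordinate, we deduce that for every $i$ and every real $s$
\[
   \sum_xw(x)(1-\cos sx_i)\le1-\phi(s)=\frac12\int_\R\|F(\xi+s)-F(\xi)\|^2\,d\xi .
\]
We divide by $\pi s^2$ and integrate over $s\in\R$. All terms are non-negative and
$\int_\R(1-\cos sx_i)s^{-2}\,ds=\pi|x_i|$, so $\sum_xw(x)|x_i|\le\E$. Summing over $i$
proves $(i)$.

$(ii)$ Write $R_j=R_{jj}(0)$. As the cosets $x^{(j)}+\Lambda$ are distinct,
\[
   1-S_2=w(0)=\sum_{j=1}^m\|R_j\|^2 .
\]
We bound this by discarding atypical eigenvalues, a device familiar from the strong
converse for quantum channels \cite{Wi}.

Let $\mu_1(\xi)\ge\cdots\ge\mu_d(\xi)$ be the eigenvalues of $F(\xi)^2$. Then
$\mu_k(\xi)\,d\xi$ is a probability measure on $\{1,\ldots,d\}\times\R$. With respect
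to it, $-\log\mu_k(\xi)$ is integrable and has mean $h_1$. The eigenvalues of
$F_n(\xi)^2$ are the products $\prod_i\mu_{k_i}(\xi_i)$. Let $F_n'(\xi)$ be obtained from
$F_n(\xi)$ by replacing with zero each eigenvalue whose square is less than
$e^{-n(h_1+\epsilon)}$. By the weak law of large numbers,
\[
   \delta_1:=1-\int_{\R^n}\|F_n'(\xi)\|^2\,d\xi=o(1).
\]
Moreover, since $\int\|F_n'\|^2\le1$,
\begin{equation}
   \int_{\R^n}\rank F_n'(\xi)\,d\xi\le e^{n(h_1+\epsilon)}.
   \label{eq:rank}
\end{equation}
Next let $\Omega_n=\Omega^{\otimes n}$, and let $P$ be the orthogonal projection onto the
span of its eigenvectors with eigenvalue at most $e^{-n(h_2-\epsilon)}$. The
eigenvalues of $\Omega$ form a probability distribution of entropy $h_2$, so in the
same way
\[
   \delta_2:=\tr\big(\Omega_n(I-P)\big)=o(1).
\]
Neither $\delta_1$ nor $\delta_2$ depends on $X$.

Define $G'$ and $R_j'$ by (\ref{eq:G}) and (\ref{eq:R}) with $F_n'$ in place of $F_n$. We
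shall treat separately the three terms in
\begin{equation}
   R_j=R_j(I-P)+(R_j-R_j')P+R_j'P .
   \label{eq:split}
\end{equation}
Unfolding (\ref{eq:G}) shows that each diagonal block of $\int_\T G^2$ equals
$m^{-1}\Omega_n$. Thus by Bessel's inequality
\begin{equation}
   \sum_j\|R_j(I-P)\|^2\le\int_\T\big\|G(\xi)\big(I_m\otimes(I-P)\big)\big\|^2\,d\xi=\delta_2 .
   \label{eq:t1}
\end{equation}

We have $G'^2\le G^2$, and therefore $G'\le G$. It follows that $\tr(GG')\ge\tr(G'^2)$,
whence $\|G-G'\|^2\le\|G\|^2-\|G'\|^2$. Another application of Bessel's inequality gives
\begin{equation}
   \sum_j\|(R_j-R_j')P\|^2\le\int_\T\|G-G'\|^2\le\delta_1 .
   \label{eq:t2}
\end{equation}

Finally, $R_j'$ is positive, and so
\[
   \|R_j'P\|^2=\tr\big(R_j'\,(R_j')^{1/2}P(R_j')^{1/2}\big)
   \le\|PR_j'P\|_{\mathrm{op}}\tr R_j' .
\]
Let $\psi$ be a unit vector in the range of $P$. Let $\Psi$ be the vector whose $j$th
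block is $\psi$ and whose other blocks vanish. By the Cauchy--Schwarz inequality
\[
   \langle R_j'\psi,\psi\rangle^2
   =\frac1V\Big(\int_\T\langle G'\Psi,\Psi\rangle\Big)^2
   \le\int_\T\langle G'^2\Psi,\Psi\rangle
   \le\int_\T\langle G^2\Psi,\Psi\rangle
   =\frac{\langle\Omega_n\psi,\psi\rangle}{m}.
\]
Hence $\|PR_j'P\|_{\mathrm{op}}^2\le m^{-1}e^{-n(h_2-\epsilon)}$. For the traces we use
$(\tr G')^2\le\|G'\|^2\rank G'$ and $\rank G'(\xi)\le\sum_\eta\rank F_n'(\xi+\eta)$.
Together with (\ref{eq:rank}) these give
\[
   \Big(\sum_j\tr R_j'\Big)^2=\frac1V\Big(\int_\T\tr G'\Big)^2
   \le\frac1V\int_\T\|G'\|^2\int_\T\rank G'\le\frac{e^{n(h_1+\epsilon)}}{V}.
\]
By (\ref{eq:mV}) and the hypothesis on $\rho$ we conclude that
\begin{equation}
   \sum_j\|R_j'P\|^2\le\left(\frac{e^{n(h_1-h_2+2\epsilon)}}{(2\pi)^n\rho}\right)^{1/2}
   \le e^{-n\epsilon/2}.
   \label{eq:t3}
\end{equation}
Combining (\ref{eq:split})--(\ref{eq:t3}), we obtain
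$w(0)\le3(\delta_1+\delta_2+e^{-n\epsilon/2})=o(1)$.
\end{proof}

In view of (\ref{eq:ratio}), what remains is a problem in one variable: to find an
admissible $F$ for which
\begin{equation}
   \kappa(F)=\frac{\E\,e^{h_1-h_2}}{2\pi}
   \label{eq:kappa}
\end{equation}
is small. We do this in Section \ref{sec:short}, which proves Theorem \ref{thm:short}
and is independent of the next two sections. First we deduce the arithmetic results.

\section{Small radicals: Proof of Theorem \ref{thm:abc}}

The passage from short vectors to triples is that of van Frankenhuysen \cite{vF} and
Bright \cite{Br}. We give the details, as Theorem \ref{thm:szpiro} requires the two
smooth numbers to be of comparable size. Put
\[
   C_0=4\sqrt{2/(e\kappa_0)}=6.8307\ldots .
\]

\begin{lemma} \label{lem:uv}
Let $0<C<C_0$. There are pairs of coprime odd positive integers $u,v$, with $u$
arbitrarily large, such that $v<u\le2v$, $32\mid u-v$, and
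\[
   \rad\big(uv(u-v)\big)\le(u-v)\exp(-C\LL(u)).
\]
\end{lemma}

\noindent {\it Proof of Theorem \ref{thm:abc}.}
Apply Lemma \ref{lem:uv} with $C=6.83$ and take $(a,b,c)=(u-v,v,u)$. Since $a<c$, the
required inequality follows. $\Box$

\medskip
\noindent {\it Proof of Lemma \ref{lem:uv}.}
Let $y$ be a large integer and let $p_1,\ldots,p_n$ be the odd primes up to $y$. All
asymptotic statements refer to $y\to\infty$. By the prime number theorem
$n\sim y/\log y$ and
\[
   \pi(y)\log y-\vartheta(y)=\int_2^y\frac{\pi(t)}{t}\,dt\sim\frac{y}{\log y}.
\]
Consequently
\begin{equation}
   p_1\cdots p_n=y^ne^{-(1+o(1))n}.
   \label{eq:primorial}
\end{equation}
Define the integer $\ell$ by $2^{\ell-1}<(ey)^n\le2^\ell$. The vectors $\nu\in\Z^n$ which
satisfy
\begin{equation}
   \prod_{i=1}^np_i^{\nu_i}\equiv1\pmod{2^\ell}
   \quad\text{and}\quad
   \sum_{i=1}^n\nu_i\lfloor y^3\log p_i\rfloor\equiv0\pmod{y^6}
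   \label{eq:cong}
\end{equation}
form a subgroup of index at most $2^\ell y^6$. Its image under the map
$\nu\mapsto(\nu_i\log p_i)_{i\le n}$ is a lattice $\Lambda$ with
\[
   (\det\Lambda)^{1/n}\le(2y^6)^{1/n}\,ey\log y=(1+o(1))\,ey\log y .
\]
By Theorem \ref{thm:short} there is a solution $\nu\ne0$ of (\ref{eq:cong}) with
\begin{equation}
   \sum_{i=1}^n|\nu_i|\log p_i\le(e\kappa_0+o(1))y^2<y^2 .
   \label{eq:height}
\end{equation}
Write $\prod_ip_i^{\nu_i}=u/v$ in lowest terms. Changing the sign of $\nu$ if necessary, we
may suppose that $u>v$. Then $u,v$ are odd and $2^\ell\mid u-v$. In particular
$32\mid u-v$ and $u\to\infty$.

By (\ref{eq:height}) the sum in (\ref{eq:cong}) has absolute value less than $y^5$, and so
it vanishes. Since $\log p_i>1$, it follows that
\[
   \log(u/v)\le y^{-3}\sum_i|\nu_i|\le1/y .
\]
Thus $u\le2v$. The left side of (\ref{eq:height}) is $\log(uv)$, and therefore
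$\log u\le(e\kappa_0/2+o(1))y^2$. As $\LL$ is eventually increasing, we obtain
\begin{equation}
   \LL(u)\le(1+o(1))\sqrt{\frac{e\kappa_0}{2}}\,\frac{y}{2\log y}
   =\frac{(2+o(1))n}{C_0}.
   \label{eq:Lu}
\end{equation}
On the other hand, (\ref{eq:primorial}) and the choice of $\ell$ give
\[
   \rad\big(uv(u-v)\big)\le p_1\cdots p_n\,\frac{u-v}{2^{\ell-1}}
   \le(u-v)e^{-(2+o(1))n}.
\]
The lemma follows on comparing this with (\ref{eq:Lu}). $\Box$

\section{Large discriminants: Proof of Theorem \ref{thm:szpiro}}

Like Masser \cite{Ma}, we use Frey curves. Suppose that $\alpha,\beta,\gamma$ are coprime
non-zero integers with $\alpha+\beta+\gamma=0$, $\alpha\equiv-1\pmod4$, and $32\mid\beta$.
Then the curve
\[
   Y^2=X(X-\alpha)(X+\beta)
\]
is semistable, its conductor is $\rad(\alpha\beta\gamma)$, and its minimal discriminant
is $2^{-8}(\alpha\beta\gamma)^2$ (see \cite[\S4.1]{Se}).

\medskip
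\noindent {\it Proof of Theorem \ref{thm:szpiro}.}
Fix $C$ with $6.83<C<C_0$ and let $u,v$ be given by Lemma \ref{lem:uv}. We take
$(\alpha,\beta,\gamma)=\pm(v,u-v,-u)$, with the sign chosen so that
$\alpha\equiv-1\pmod4$. Since $u-v\le v<u$, the resulting curve satisfies
\[
   |\Delta|=2^{-8}\big(uv(u-v)\big)^2\ge2^{-8}(u-v)^6\ge2^{-8}N^6\exp(6C\LL(u)).
\]
We have $6\le N\le u$, and so $\LL(N)\le\LL(u)$ once $u$ is large. As $6C>40.98$, the
stated inequality holds for all large $u$. The discriminants tend to infinity with $u$,
so we obtain infinitely many curves. $\Box$

\section{Short vectors: Proof of Theorem \ref{thm:short}} \label{sec:short}

We make the substitution
\[
   \xi=\tan\theta,\qquad z=e^{2i\theta}=\frac{1+i\xi}{1-i\xi}
   \qquad\Big(-\frac\pi2<\theta<\frac\pi2\Big).
\]
For each positive integer $r$,
\begin{equation}
   (1+\xi^2)^{-r}=\cos^{2r}\theta=4^{-r}\sum_{|j|\le r}\binom{2r}{r+j}z^j .
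   \label{eq:cos}
\end{equation}
Let
\[
   g(\xi)=\frac{256}{63\pi}\,(1+\xi^2)^{-6}.
\]
Since $d\xi=d\theta/\cos^2\theta$, the case $r=5$ of (\ref{eq:cos}) shows that for $j\in\Z$
\begin{equation}
   \int_\R g(\xi)z^j\,d\xi=\frac1{252}\binom{10}{5+j}.
   \label{eq:mom}
\end{equation}
In particular $g$ is a probability density. Our choice of $F$ is
\begin{equation}
   F(\xi)=\sqrt{\frac{g(\xi)}{2026}}\;UBU^*,\qquad
   U=\diag(z^{-1},1,z),\qquad
   B=\begin{pmatrix}3&10&2\\10&40&10\\2&10&3\end{pmatrix}.
   \label{eq:F}
\end{equation}
The vectors $(1,4,1)$, $(1,0,-1)$, and $(2,-1,2)$ are eigenvectors of $B$ with
eigenvalues $45$, $1$, and $0$. Hence $B$ is positive, $\|B\|^2=2026$, and
$\int\|F\|^2=1$. The calculation of $\E$ below shows that it is finite, so $F$ is
admissible. We make no claim that this choice is optimal. Its advantage is that $\E$,
$h_1$, and $h_2$ can be found exactly.

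\subsection{Evaluation of $\E$}
By (\ref{eq:cos}), $F$ is a Laurent polynomial $\sum_jA_jz^j$ with matrix coefficients.
We have
\[
   \frac{d\xi\,d\xi'}{(\xi-\xi')^2}=\frac{d\theta\,d\theta'}{\sin^2(\theta-\theta')},
\]
and $F$ has period $\pi$ as a function of $\theta$. Putting $\theta'=\theta+\tau$ and
applying Parseval's identity in $\theta$, we find that
\[
   \E=\frac1{2\pi}\sum_j\pi\|A_j\|^2\int_{-\pi/2}^{\pi/2}\frac{4\sin^2j\tau}{\sin^2\tau}\,d\tau
   =2\pi\sum_j|j|\,\|A_j\|^2 .
\]
The $(k,l)$ entry of $F$ is
\[
   \left(\frac{256}{63\pi\cdot2026}\right)^{1/2}\frac{B_{kl}}{64}
   \sum_{|j|\le3}\binom6{3+j}z^{j+k-l}.
\]
It follows that
\[
   \E=\frac1{504\cdot2026}\sum_{k,l}B_{kl}^2\,s_{|k-l|},
   \quad\text{where}\quad
   s_r=\sum_{|j|\le3}|j+r|\binom6{3+j}^2 .
\]
The squared binomial coefficients are $1,36,225,400,225,36,1$, and so $s_0=600$,
$s_1=1000$, and $s_2=1850$. The sums of $B_{kl}^2$ over $|k-l|=0,1,2$ are $1618$, $400$,
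and $8$ respectively. Therefore
\begin{equation}
   \E=\frac{1618\cdot600+400\cdot1000+8\cdot1850}{504\cdot2026}
   =\frac{1385600}{504\cdot2026}.
   \label{eq:E}
\end{equation}

\subsection{Evaluation of $h_1$}
The non-zero eigenvalues of $F(\xi)^2$ are $\frac{2025}{2026}g(\xi)$ and
$\frac1{2026}g(\xi)$. Thus
\[
   h_1=-\int_\R g\log g\,d\xi+h_0,\qquad
   h_0=\log2026-\frac{2025}{2026}\log2025=0.004251\ldots .
\]
From the Fourier series
\[
   \log(1+\xi^2)=-\log\cos^2\theta=2\log2+2\sum_{j\ge1}\frac{(-1)^j}{j}\cos2j\theta
\]
and (\ref{eq:mom}) we obtain
\[
   \int_\R g(\xi)\log(1+\xi^2)\,d\xi
   =2\log2-\frac2{252}\Big(210-\frac{120}2+\frac{45}3-\frac{10}4+\frac15\Big)
   =2\log2-\frac{1627}{1260}.
\]
Hence
\begin{equation}
   h_1=\log\frac{63\pi}{256}+12\log2-\frac{1627}{210}+h_0
   =\log(1008\pi)-\frac{1627}{210}+h_0 .
   \label{eq:h1}
\end{equation}

\subsection{Evaluation of $h_2$}
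The $(k,l)$ entry of $F(\xi)^2$ is $g(\xi)z^{k-l}(B^2)_{kl}/2026$. For $|j|=0,1,2$ the
integral (\ref{eq:mom}) equals $1$, $5/6$, and $10/21$. We thus have
\[
   B^2=\begin{pmatrix}113&450&112\\450&1800&450\\112&450&113\end{pmatrix},\qquad
   \Omega=\frac1{6078}\begin{pmatrix}339&1125&160\\1125&5400&1125\\160&1125&339\end{pmatrix}.
\]
The vector $(1,0,-1)$ is an eigenvector of $6078\,\Omega$ with eigenvalue $179$. On its
orthogonal complement, $6078\,\Omega$ has trace $5899$ and determinant
$499\cdot5400-2\cdot1125^2=163350$. The eigenvalues $\mu$ of $\Omega$ are therefore as
follows.
\[
\begin{array}{c|c|c}
   6078\,\mu & \mu & -\mu\log\mu\\ \hline
   \frac12\big(5899+\sqrt{34144801}\big)\rule{0pt}{12pt} & 0.965971\ldots & 0.033442\ldots\\[2pt]
   179 & 0.029450\ldots & 0.103814\ldots\\[2pt]
   \frac12\big(5899-\sqrt{34144801}\big) & 0.004577\ldots & 0.024657\ldots
\end{array}
\]
Adding the last column gives
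\begin{equation}
   h_2>0.16191 .
   \label{eq:h2}
\end{equation}

\medskip
\noindent {\it Proof of Theorem \ref{thm:short}.}
We insert (\ref{eq:E}), (\ref{eq:h1}), and (\ref{eq:h2}) in (\ref{eq:kappa}) and obtain
\begin{align*}
   \log\kappa(F)&=\log\frac{1385600}{2026}-\frac{1627}{210}+h_0-h_2\\
   &<6.52783-7.74761+0.00426-0.16191=-1.37743 .
\end{align*}
Since $\log\kappa_0=-1.37713\ldots$, we may fix $\epsilon>0$ with
$\kappa(F)e^{3\epsilon}<\kappa_0$.

The first assertion of the theorem is unchanged when the periodic set $X$ is dilated.
We may therefore assume that
\[
   2\pi\rho^{1/n}=e^{h_1-h_2+3\epsilon}.
\]
By (\ref{eq:ratio}) and Proposition \ref{prop:main} there are distinct $x,x'\in X$ with
\[
   |x-x'|_1\le\frac{S_1}{S_2}\le(1+o(1))\,n\E
   =(1+o(1))\,\kappa(F)e^{3\epsilon}\,n\rho^{-1/n}.
\]
The term $o(1)$ is uniform in $X$, and so the right side is at most
$\kappa_0n\rho^{-1/n}$ for all large $n$.

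Now suppose that $X$ is the set of centres of a periodic packing by translates of
$\{x:|x|_1\le r/2\}$, a body of volume $r^n/n!$. Distinct centres are at $\ell_1$
distance at least $r$, so $r\le\kappa_0n\rho^{-1/n}$. The packing has density
\[
   \frac{\rho\,r^n}{n!}\le\frac{(\kappa_0n)^n}{n!}\le(e\kappa_0)^n<0.686^n .
\]
Given an arbitrary packing by translates, we may retain those which lie inside a large
cube and repeat them periodically. This produces periodic packings whose densities
approach the upper density of the original one, and the second assertion follows. $\Box$

\end{document}
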